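\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\Sf}{\mathfrak S}
\newcommand{\bo}{\mathbf o}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Far}{Far}

\title{Equational Noetherianity of Weakly Acylindrical\\ Hierarchically Hyperbolic Groups}
\author{Claude}
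\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a hierarchically hyperbolic group is equationally noetherian whenever the stabilizer of each domain acts weakly acylindrically on the associated hyperbolic space. Colorability is not needed. In particular, mapping class groups are equationally noetherian. We also construct a colorable hierarchically hyperbolic group that is not equationally noetherian.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group and let $\mathbb F_n$ be the free group of rank $n$. We regard a subset $\Sigma\subseteq\mathbb F_n$ as a system of equations, and write $V_\Gamma(\Sigma)\subseteq\Gamma^n$ for the set of tuples on which every word of $\Sigma$ evaluates to $1$. This paper is about the following analogue of Hilbert's basis theorem.

\begin{defn}
The group $\Gamma$ is \textbf{equationally noetherian} if every system $\Sigma$ in finitely many unknowns has a finite subsystem $\Sigma_0$ with $V_\Gamma(\Sigma_0)=V_\Gamma(\Sigma)$.
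\end{defn}

The property holds for linear groups \cite{BMR}, hyperbolic groups \cite{Se2,WR}, groups hyperbolic relative to equationally noetherian subgroups \cite{GH}, and $3$-manifold groups \cite{GHL}. It passes to subgroups, and for finitely generated groups it implies the Hopf property.

\subsubsection*{Hierarchically hyperbolic groups}

A hierarchically hyperbolic group (HHG) $\Gamma$ comes with a set $\Sf$ of domains and a hyperbolic space $\C U$ for each $U\in\Sf$ \cite{BHS1,BHS2}. The stabilizer $\Gamma_U$ of $U$ acts on $\C U$. Ohana \cite{Oh} proved that a colorable HHG is equationally noetherian if it is \emph{strictly acylindrical}. This means that a finite index subgroup acts acylindrically on each of the quasi-trees of metric spaces \cite{BBF} given by the coloring. He noted that mapping class groups fail this condition, and proposed extending the result to the weak acylindricity of Sela \cite{Se3}. We use that notion in the following form.

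\begin{defn}
Given an isometric action on a metric space, let $Q_r$ be the set of group elements that move every point by at most $r$. The action is \textbf{weakly acylindrical} if there is $\rho\ge0$ with the following property. For every $\varepsilon$ there are $R$ and $N$ such that, whenever $d(x,y)\ge R$, the elements moving both $x$ and $y$ by at most $\varepsilon$ are covered by $N$ translates of $Q_\rho$.

An HHG is \textbf{weakly acylindrical} if the action of $\Gamma_U$ on $\C U$ is weakly acylindrical for every $U\in\Sf$.
\end{defn}

We obtain the proposed extension, and remove colorability as well.

\begin{thm}\label{thm:main}
Every weakly acylindrical HHG is equationally noetherian.
\end{thm}

This contains the theorem of \cite{Oh}. In fact strict acylindricity forces an HHG to be hyperbolic (Remark~\ref{rem:strict}), while weak acylindricity allows product regions.

\begin{cor}\label{cor:mcg}
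The mapping class group of an orientable surface of finite type is equationally noetherian.
\end{cor}

Corollary~\ref{cor:mcg} has been announced as work in preparation by Groves, and by Groves, Hull and Liang, but we know of no written proof. It is the missing hypothesis in Fujiwara's theorem on growth rates \cite{Fu}. So the exponential growth rates of a mapping class group, taken over all finite generating sets, form a well-ordered set.

The remaining hypothesis in Theorem~\ref{thm:main} cannot be dropped.

\begin{thm}\label{thm:counter}
There is a colorable HHG that is not equationally noetherian. It acts freely and cocompactly on a product of two locally finite trees.
\end{thm}

The proof of Theorem~\ref{thm:main} takes place in an ultrapower $\Gamma^*$. We show that the inclusion of any finitely generated subgroup into $\Gamma^*$ factors through a finitely presented group.

Section~\ref{sec:acyl} treats a single acylindrical action. It builds on Sela's shortening and descending chain arguments \cite{Se1}, as developed in \cite{JS,WR,GH}. The use of bounded subgroups and of iterated splittings follows \cite{JS,Oh}, and for finitely generated groups the conclusion is close to that of \cite[Section~2]{Oh}. We need infinitely generated bounded subgroups, so we give a separate proof, in which a compactness argument replaces the JSJ decomposition. Section~\ref{sec:product} proves Theorem~\ref{thm:counter}. Section~\ref{sec:general} filters $\Gamma^*$ by the level of the domains on which an element has infinite projection, and proves Theorem~\ref{thm:main} by induction on the level. The rewriting of paths used there is similar in spirit to the model-theoretic study of buildings and curve graphs in \cite{BMZ,DKN}.

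\begin{rem}
We assume familiarity with hyperbolic spaces, Bass--Serre theory and the definition of an HHG. The deeper results that we use are stated where they are needed.
\end{rem}

\section{Acylindrical Actions and Limit Groups over Them}\label{sec:acyl}

\subsection{Ultrapowers and Finite Presentations}

Fix a non-principal ultrafilter $\omega$ on $\N$, and write $Z^*$ for the ultrapower of $Z$. The finitely generated subgroups of $\Gamma^*$ are the limit groups over $\Gamma$. A set or a condition is \textbf{internal} if it is an ultraproduct of sets or conditions. A number in $\R^*$ is \textbf{finite} if it is bounded by a real number. For $r\geq 0$ and $\lambda>0$ we write $r=O(\lambda)$ if $r/\lambda$ is finite, and $r=o(\lambda)$ if $r/\lambda$ is less than every positive real.

We use two standard principles. First, a non-empty internal subset of $\N^*$ has a least element. Second, ultrapowers satisfy \textbf{saturation}: a countable system of internal conditions, each in finitely many unknowns, has a solution if all its finite subsystems do. In particular, an internal set covered by countably many internal sets is covered by finitely many of them.

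A group is \textbf{finitely presented relative to} $P_1,\dots,P_m$ if it is obtained from $P_1*\dots*P_m$ by adding a finite set of generators and finitely many relations.

\begin{defn}
A homomorphism to $\Gamma^*$ is \textbf{tame} if it factors through a finitely presented group. A subgroup of $\Gamma^*$ is tame if its inclusion is.
\end{defn}

Subgroups and conjugates of tame subgroups are tame. If $M$ is finitely presented relative to $P_1,\dots,P_m$, then a homomorphism $M\to\Gamma^*$ that is tame on each $P_i$ is tame. To see this, replace each $P_i$ in the presentation by a finitely presented group through which it factors.

\begin{lem}\label{lem:tame}
If every finitely generated subgroup of $\Gamma^*$ is tame, then $\Gamma$ is equationally noetherian.
\end{lem}

\begin{proof}
Suppose that $\Sigma=\{w_1,w_2,\dots\}\subseteq\mathbb F_n$ has no equivalent finite subsystem. Choose $\varphi_i:\mathbb F_n\to\Gamma$ killing $w_1,\dots,w_i$ but not all of $\Sigma$. The limit $\varphi:\mathbb F_n\to\Gamma^*$ kills $\Sigma$. Factor the inclusion of its image $L$ as $L\to M\to\Gamma^*$, with $M$ finitely presented. The second map is the limit of homomorphisms $\psi_i:M\to\Gamma$. For $\omega$-almost all $i$, the composition of $\mathbb F_n\to L\to M$ with $\psi_i$ agrees with $\varphi_i$ on a basis. Then $\varphi_i$ kills $\Sigma$, a contradiction.
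\end{proof}

The next observation is well known; compare \cite[Section~2]{Os}.

\begin{lem}\label{lem:relpres}
Let $R$ be finitely presented relative to subgroups $P_1,\dots,P_m$, with finite set $W$ of additional generators, and let $S\subseteq R$ be finite. There are finite sets $F_i\subseteq P_i$ with the following property. For any subgroups $P_i'$ with $F_i\subseteq P_i'\le P_i$, the group $R'=\langle W,P_1',\dots,P_m'\rangle$ contains $S$, is finitely presented relative to the $P_i'$, and satisfies $R'\cap P_i=P_i'$.
\end{lem}

\begin{proof}
Let $F_i$ consist of the letters from $P_i$ that occur in the relators or in chosen words for the elements of $S$. Let $R''$ be defined by the same presentation over the $P_i'$. Each $P_i'$ embeds in $R''$, and $R$ is obtained from $R''$ by amalgamating each $P_i$ along $P_i'$. The normal form theorem gives $R''=R'$ and $R'\cap P_i=P_i'$.
\end{proof}

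\subsection{Bounded and Small Subgroups}

For the rest of this section $\Gamma$ acts acylindrically on a hyperbolic graph $X$. Points of $X$ are vertices, so distances are integers. Let $T$ be the quotient of $X^*$ that identifies points at finite distance.

We recall some standard facts \cite{Bo,DGO}. Each element of $\Gamma$ is elliptic or loxodromic, and the translation lengths of loxodromics have a positive lower bound. A loxodromic $u$ lies in a unique maximal virtually cyclic subgroup $E(u)$. This group acts on the axis of $u$ by translations and reflections, up to uniformly bounded error. Its orientation preserving subgroup $E^+(u)$ maps onto $\Z$ with kernel of uniformly bounded order. Hence, for a fixed $k$, the $k$-th powers of the center of $E^+(u)$ form an infinite cyclic group $Z(u)$ of uniformly bounded index in $E(u)$. It is inverted by $E(u)\setminus E^+(u)$.

We use the same notation for loxodromic $u\in\Gamma^*$, where now $Z(u)\cong\Z^*$. Every element $v\in E(u)$ of infinite order is loxodromic, with $E(v)=E(u)$. If $E(u)\cap gE(u)g^{-1}$ is infinite, then $g\in E(u)$.

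\begin{defn}
A subgroup of $\Gamma^*$ is \textbf{bounded} if it fixes a point of $T$. It is \textbf{small} if it is virtually cyclic (possibly finite) or lies in some $E(u)$.
\end{defn}

Finite subgroups, and cyclic subgroups generated by elliptic elements, are bounded. A small group that has infinite intersection with $E(u)$ lies in $E(u)$.

\begin{lem}\label{lem:small}
Let $A$ be small. Its centralizer in $\Gamma^*$ is the centralizer of a finite subset of $A$. If $A$ is also bounded, then it is virtually cyclic.
\end{lem}

\begin{proof}
We may assume that $A\le E(u)$ is infinite. An element commuting with a non-trivial element of $A\cap Z(u)$ lies in $E^+(u)$, so it centralizes $Z(u)$. Since $A\cap Z(u)$ has finite index in $A$, the first claim follows. Write $Z(u)=\{z^n:n\in\Z^*\}$. If $z^n$ has finite translation length then $n$ is finite, which gives the second claim.
\end{proof}

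\begin{lem}\label{lem:arc}
There is $N\in\N$ with the following property. Let $\lambda$ be infinite, let $x,y\in X^*$ satisfy $d(x,y)\ge\lambda$, and let $A\le\Gamma^*$ be a group whose elements move $x$ and $y$ by $o(\lambda)$. If $|A|>N$, then $A\le E^+(u)$ for a loxodromic $u\in A$ whose axis passes within $o(\lambda)$ of $x$ and of $y$.
\end{lem}

\begin{proof}
This is the usual commutator argument. Let $\sigma$ be a geodesic from $x$ to $y$. By thinness of quadrilaterals, each $g\in A$ acts on $\sigma$, outside an $o(\lambda)$-neighborhood of its ends, as a shift up to uniformly bounded error. If the shift exceeds a certain uniform constant, then $g$ is loxodromic and this part of $\sigma$ is uniformly close to its axis. The remaining elements of $A$, and all commutators, move the middle of $\sigma$ by a uniformly bounded amount. By acylindricity there are at most $N$ such elements, for a uniform $N$.

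So if $|A|>N$, there is a loxodromic $u\in A$ with the required axis. For $g\in A$, two of the commutators $[g,u^k]$ with $0\le k\le N$ coincide. Thus $g$ commutes with a non-trivial power of $u$, and $g\in E^+(u)$.
\end{proof}

Fix this $N$. Call a subgroup \textbf{large} if it has more than $N$ elements and lies in no $E(u)$. By Lemma~\ref{lem:arc}, a large subgroup fixes at most one point of $T$. A group with no finitely generated large subgroup is finite or lies in some $E(u)$. By Lemma~\ref{lem:small} we get:
\begin{equation}\label{eq:large}
\text{a bounded subgroup is finitely generated or has a finitely generated large subgroup.}
\end{equation}
In particular, a countable subgroup of $\Gamma^*$ has a countable family of bounded subgroups such that each of its bounded subgroups lies in a member of the family.

\begin{defn}
A subgroup $H\le\Gamma^*$ has \textbf{finite type} if it is countable and is generated by a finite set $S$ and finitely many bounded subgroups $P_i$. We call $S$ a \textbf{test set} if each $\langle S\cap P_i\rangle$ is large or equal to $P_i$.
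\end{defn}

Test sets exist by \eqref{eq:large}. A point of $T$ fixed by a test set is fixed by $H$.

\subsection{Hierarchies of Splittings}

A \textbf{small splitting} of $H\le\Gamma^*$ is an action without inversions on a simplicial tree, with finite quotient and small edge stabilizers, in which all bounded subgroups of $H$ are elliptic. A \textbf{hierarchy} of $H$ is obtained by choosing a small splitting of $H$, then small splittings of its vertex groups, and so on for finitely many steps (possibly none). The finitely many final vertex groups are its \textbf{leaves}. We call $H$ \textbf{good} if it has a hierarchy with bounded leaves, and \textbf{bad} otherwise. A group that has a hierarchy with good leaves is good.

\begin{thm}\label{thm:acyl}
Every subgroup of $\Gamma^*$ of finite type is good.
\end{thm}

The proof occupies the rest of this section. We first fix notation for gluing homomorphisms. Consider a splitting of $H$ with vertex groups $H_v$. An oriented edge $e$ from $v$ to $w$ in the quotient graph has an edge group $C_e\le H_v$ and an element $t_e=t_{\bar e}^{-1}\in H$ with $t_e^{-1}C_et_e=C_{\bar e}$. Each $h\in H$ is a product $h_0t_{e_1}h_1\cdots t_{e_k}h_k$ along a loop at a base vertex $v_0$. Suppose that homomorphisms $\varphi_v:H_v\to\Gamma^*$ and elements $g_e=g_{\bar e}^{-1}$ satisfy
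\begin{equation}\label{eq:glue}
\varphi_v(c)=g_e\,\varphi_w(t_e^{-1}ct_e)\,g_e^{-1}\qquad(c\in C_e).
\end{equation}
Then $\varphi(h)=\varphi_{v_0}(h_0)g_{e_1}\cdots g_{e_k}\varphi_{v_0}(h_k)$ defines a homomorphism that agrees with each $\varphi_v$ up to conjugation. Every homomorphism arises in this way. Suppose in particular that $\psi:H\to\Gamma^*$ is given and that $\varphi_v=c_e\psi(\cdot)c_e^{-1}$ on each $C_e$. Then \eqref{eq:glue} holds with
\begin{equation}\label{eq:ge}
g_e=c_e\,\psi(t_e)\,c_{\bar e}^{-1}.
\end{equation}

A subgroup of $\Gamma^*$ is \textbf{admissible} if it is countable and is generated by finitely many subgroups, each bounded or small. Groups of finite type are admissible. For a hierarchy $\HH$ of $H$, let $\Omega(\HH)$ be the set of homomorphisms $H\to\Gamma^*$ that restrict on each leaf to conjugation by an element of $\Gamma^*$.

\begin{lem}\label{lem:hier}
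Let $\HH$ be a hierarchy of an admissible group $H$.
\begin{enumerate}
\item Every bounded subgroup of $H$ is conjugate into a leaf. Every small subgroup is generated by a finite set and a subgroup that is conjugate into a leaf.
\item The leaves are admissible. Every admissible $H'\le H$ has a hierarchy whose leaves are conjugate in $H$ into leaves of $\HH$.
\item If the leaves are bounded, then $H$ is finitely presented relative to them.
\item For every finite $W\subseteq H$, the set $\{\varphi|_W:\varphi\in\Omega(\HH)\}$ is internal.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The first claim is clear. For the second it suffices to show that, in one small splitting, a small group $A$ is generated by a finite set and an elliptic subgroup. We may assume $A\le Z(u)$. If $A$ contains a hyperbolic element, it acts on a line by translations, with elliptic kernel and cyclic image.

Suppose that all elements of $A$ are elliptic but $A$ is not. Then there is a ray $e_1,e_2,\dots$ along which the groups $A\cap\Stab(e_n)$ increase without stabilizing. For large $n$ they are infinite, so $\Stab(e_n)\le E(u)$. If $e_n=he_m$ with $m,n$ large, then $h\in E(u)$, so $h$ normalizes every subgroup of $Z(u)$. Hence $Z(u)\cap\Stab(e_n)=Z(u)\cap\Stab(e_m)$. There are finitely many orbits of edges, so this is a contradiction.

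(2) In one small splitting, $H'$ is generated by a finite set and finitely many elliptic subgroups, each bounded or small. So it preserves a subtree with finite quotient. Each vertex group of this subtree is generated by a finite set, finitely many edge groups, and finitely many conjugates of those elliptic subgroups \cite[Section~1.4]{Gu}. It is therefore admissible. Now iterate.

(3) By (1) and Lemma~\ref{lem:small}, all edge groups in $\HH$ are finitely generated. So each group in $\HH$ is finitely presented relative to its vertex groups.

(4) Induct on the number of steps. The case of no steps is clear. In general, the elements of $\Omega(\HH)$ are glued from elements $\varphi_v\in\Omega(\HH_v)$, where $\HH_v$ is the hierarchy of $H_v$. It suffices to show that \eqref{eq:glue} can be checked on a fixed finite subset of $C_e$. Applying (1) on both sides of $e$, we see that $C_e$ is generated by a finite set and a subgroup $C'$ on which both sides of \eqref{eq:glue} are conjugations, whatever the $\varphi_v$ are. By Lemma~\ref{lem:small}, two conjugations agree on $C'$ once they agree on a fixed finite subset.
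\end{proof}

By (2), admissible subgroups of good admissible groups are good. Also, finitely many hierarchies of $H$ have a \textbf{common refinement}, that is, a hierarchy each of whose leaves is conjugate into a leaf of every one of them.

\subsection{Descending Chains}

\begin{defn}
A \textbf{specialization} of $H\le\Gamma^*$ is a homomorphism $\varphi:H\to\Gamma^*$ that restricts to a conjugation on every bounded subgroup. It is \textbf{faithful} if it is injective and maps unbounded finitely generated subgroups to unbounded subgroups.
\end{defn}

Specializations can be composed, and they preserve finite type and test sets. They send elliptic elements to elliptic elements. An infinite subgroup of $E(u)$ normalizes one of its loxodromic cyclic subgroups. It follows that an injective specialization pulls small subgroups back to small subgroups, and hierarchies back to hierarchies. By \eqref{eq:large}, the inverse of a faithful specialization is a faithful specialization of the image.

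For a finite set $S\subseteq H$ and a map $\varphi:S\to\Gamma^*$, put
\[
\|\varphi\|_S=\min_{x\in X^*}\max_{s\in S}d(x,\varphi(s)x)\in\N^*.
\]
The group $\langle\varphi(S)\rangle$ is unbounded exactly when $\|\varphi\|_S\ge m$ for all $m\in\N$. So, for countable $H$, being a specialization and being a faithful specialization are each expressed by a countable system of internal conditions. The unknowns are the values of $\varphi$ and countably many conjugators.

A bad group of finite type is \textbf{minimal} if each of its specializations with bad image is faithful.

\begin{lem}\label{lem:minimal}
If there is a bad group of finite type, then there is a minimal one.
\end{lem}

\begin{proof}
Let $L_0=\langle S,C_1,\dots,C_l\rangle$ be bad, with $S$ finite and each $C_i$ bounded. Enumerate as $r_1,r_2,\dots$ the following requirements on a homomorphism $\varphi:L_0\to\Gamma^*$: that $\varphi(w)=1$, for $w\in L_0$, and that $\langle\varphi(W)\rangle$ be bounded, for finite $W\subseteq L_0$.

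Let $\varphi_0$ be the inclusion. If the composition of $\varphi_{n-1}$ with some specialization has bad image and satisfies $r_n$, let $\varphi_n$ be such a composition. Otherwise let $\varphi_n=\varphi_{n-1}$. Put $L_n=\varphi_n(L_0)$. By saturation there is $\psi:L_0\to\Gamma^*$ such that:
\begin{itemize}
\item for every $n$ we have $\psi=\theta_n\varphi_n$, with $\theta_n$ a specialization of $L_n$;
\item a requirement holds for $\psi$ only if it holds for $\varphi_n$ for all large $n$.
\end{itemize}
Indeed, any finite part of the corresponding system is solved by $\varphi_n$ for large $n$. Put $L=\psi(L_0)$. Let $\theta$ be a specialization of $L$ with bad image. If $\theta\psi$ satisfies $r_n$, then so does $\varphi_n$, and hence so does $\psi$. Thus $\theta$ is faithful. It remains to show that $L$ is bad.

Suppose that $L$ has a hierarchy with bounded leaves $P_1,\dots,P_m$. Then $L$ is finitely presented relative to them. After conjugating the $C_i$ in $L_0$ and enlarging $S$, we may assume that each $\psi(C_i)$ lies in a leaf $P_{k(i)}$. By Lemma~\ref{lem:relpres}, $P_k$ is generated by a finite set and the $\psi(C_i)$ with $k(i)=k$. So $P_k=\psi(\tilde P_k)$, where $\tilde P_k\le L_0$ is generated by a finite set and these $C_i$.

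Applying the second condition to a test set of $\tilde P_k$, we see that $\varphi_n(\tilde P_k)$ is bounded for large $n$. Then $\theta_n$ maps it isomorphically onto $P_k$. Lift the additional generators of the relative presentation to $L_0$. The finitely many relators, and the expressions for the elements of $S$, hold in $L_n$ for large $n$. This gives a homomorphism $\sigma:L\to L_n$ with $\sigma\psi=\varphi_n$ on $S$ and on each $\tilde P_k$, hence on $L_0$. So $\theta_n$ is an isomorphism. It pulls the hierarchy back to a hierarchy of $L_n$ with bounded leaves $\varphi_n(\tilde P_k)$. But $L_n$ is bad.
\end{proof}

\begin{prop}\label{prop:oneended}
If Theorem~\ref{thm:acyl} fails, there is a minimal bad group $H$, generated by a finite set and a finite family $\PP$ of bounded subgroups, that does not split relative to $\PP$ over a group of order at most $N$.
\end{prop}

\begin{proof}
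Let $L=\langle S,C_1,\dots,C_l\rangle$ be minimal bad. Let $\mathcal Q$ be a finite family of bounded subgroups that includes the $C_i$. Consider the minimal decompositions of $L$ relative to $\mathcal Q$ with edge groups of order at most $N$ and with no vertex that merely subdivides an edge.

For finitely generated groups, Linnell's accessibility theorem \cite{Li,We} bounds the number of edges in such decompositions. The same holds for $L$. Indeed, embed each $C_i$ in a finitely generated group and amalgamate these groups to $L$ along the $C_i$. The result is finitely generated, and each decomposition extends to it with the same graph and edge groups.

Let $m(\mathcal Q)$ be the largest possible number of edges. Choose $\mathcal Q$ minimizing $m(\mathcal Q)$, and a tree $\mathcal T$ realizing it. No vertex group of $\mathcal T$ splits over a group of order at most $N$ relative to the conjugates of members of $\mathcal Q$ that it contains, since otherwise we could add an edge. The infinite ones among these conjugates fall into finitely many conjugacy classes in the vertex group. Representatives of these classes generate it together with a finite set.

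Let $P\le L$ be bounded. A tree realizing $m(\mathcal Q\cup\{P\})=m(\mathcal Q)$ has the same properties as $\mathcal T$, so its vertex groups are elliptic in $\mathcal T$. Hence $P$ is elliptic in $\mathcal T$. (This use of accessibility follows \cite[Section~8]{GL}.) Thus $\mathcal T$ is a small splitting, and one of its vertex groups $H$ is bad.

Finite groups are bounded, so by \eqref{eq:ge} every specialization $\varphi$ of $H$ extends to a specialization of $L$. If $\varphi(H)$ is bad, then so is the image of $L$. The extension is then faithful, and so is $\varphi$. Hence $H$ is minimal.
\end{proof}

\subsection{Shortening}

We quote two results on $\R$-trees. Stabilizers of arcs and tripods are pointwise stabilizers. A \emph{transverse covering} is an invariant family of closed subtrees, called pieces, such that distinct pieces share at most one point and every arc is covered by finitely many pieces. Its \emph{skeleton} is the bipartite simplicial tree that joins each piece to those of its points that lie in another piece.

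\begin{thm}[{Guirardel \cite[Theorem~5.1 and Section~1.3]{Gu}}]\label{thm:rips}
Let a countable group $H$ be generated by a finite set and a finite family $\PP$ of subgroups. Let $H$ act minimally and non-trivially on an $\R$-tree $Y$, with the members of $\PP$ elliptic. Assume that tripod stabilizers have order at most $N$, and that an arc whose stabilizer has order greater than $N$ has the same stabilizer as all its subarcs. If $H$ does not split relative to $\PP$ over a group of order at most $N$, then $Y$ has a transverse covering in which each piece is one of the following:
\begin{enumerate}
\item an arc;
\item \emph{axial}: a line, on which its stabilizer acts with dense orbits and finitely generated image;
\item \emph{of Seifert type}: modulo its kernel, the action of its stabilizer is dual to an arational measured foliation on a compact $2$-orbifold.
\end{enumerate}
\end{thm}

\begin{fact}\label{fact:surface}
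Let $Q$ act on $Y$ by an action of Seifert type with finite kernel. Then $Q$ is finitely presented. The subgroups fixing a point are those that are finite or map into a boundary subgroup; call them \emph{peripheral}. They are virtually cyclic, and each is conjugate into one of finitely many of them. Moreover:
\begin{enumerate}
\item There are finitely many splittings of $Q$ over virtually cyclic groups such that a subgroup is elliptic in all of them if and only if it is peripheral.
\item There are automorphisms $\alpha_m$ of $Q$, each acting as a conjugation on every peripheral subgroup, and points $y_m\in Y$, such that $d(y_m,\alpha_m(q)y_m)\to0$ for every $q\in Q$.
\end{enumerate}
\end{fact}

For (1), take the splittings dual to a filling family of simple closed geodesics \cite[Section~5.1]{GL}. Part (2) is the surface case of the shortening argument \cite[Section~5]{RS}, \cite[Section~4]{WR}. We recall why it holds. The first return maps to shorter and shorter transversals cut the orbifold into a bounded number of thinner and thinner rectangles. Infinitely many of these decompositions have the same combinatorial type, and the homeomorphisms between them give the convergence. One can arrange for these to lie in any given finite index subgroup, by passing to a subsequence and precomposing with a fixed homeomorphism. Those that lift to $Q$ as required form such a subgroup. This is because the orbifold group has finitely many extensions by a given finite group, and virtually cyclic groups have finite outer automorphism groups.

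Let $H$ and $\PP$ be as in Proposition~\ref{prop:oneended}, and fix a test set $S$ for $\PP$. We shall shorten every faithful specialization of $H$ by one of countably many procedures.

\begin{defn}
A \textbf{recipe} consists of the following data: a finite tuple of unknowns $a=(a_1,\dots,a_m)$; words $w_s\in H*\mathbb F(a)$ for $s\in S$; and finitely many conditions on pairs $(\psi,a)$, where $\psi:H\to\Gamma^*$ and $a\in(\Gamma^*)^m$. Each condition is either an equation $w(\psi,a)=1$ with $w\in H*\mathbb F(a)$, or has the form $a_i\in Z(\psi(u))$ with $u\in H$ loxodromic.

The recipe is \textbf{valid} if there is a hierarchy $\HH$ of $H$ with the following property. For every faithful specialization $\psi$ and every solution $a$, there is a homomorphism $\varphi:H\to\Gamma^*$ with $\varphi(s)=w_s(\psi,a)$ that agrees with $\psi$ up to conjugation on each leaf of $\HH$. The recipe \textbf{shortens} $\psi$ if $\|(w_s(\psi,a))_s\|_S<\|\psi\|_S$ for some solution $a$.
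\end{defn}

\begin{prop}\label{prop:short}
Every faithful specialization of $H$ is shortened by a valid recipe.
\end{prop}

\begin{proof}
A faithful specialization identifies the hierarchies and the faithful specializations of $H$ with those of its image. So it suffices to shorten the inclusion $\iota$. Since $H$ is not bounded, $\lambda=\|\iota\|_S$ is infinite. Let $x_0$ realize it. The points of $X^*$ at distance $O(\lambda)$ from $x_0$, modulo distance $o(\lambda)$, form an $\R$-tree $\hat Y$.

\emph{Step 1: the action on $\hat Y$.}
Let $P\in\PP$ be such that $\langle S\cap P\rangle$ is large, and let $x\in X^*$ represent its fixed point in $T$. Then $d(x_0,x)=O(\lambda)$, since otherwise Lemma~\ref{lem:arc}, applied at scale $d(x_0,x)$, would contradict largeness. So every element of $H$ moves $x_0$ by $O(\lambda)$, and $H$ acts on $\hat Y$. By the choice of $\lambda$, the set $S$ has no common fixed point. Let $Y$ be the minimal $H$-invariant subtree.

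If the stabilizer of an arc has order greater than $N$, then by Lemma~\ref{lem:arc} it is an infinite subgroup of some $E^+(u)$. The arc lies in the line of $\hat Y$ defined by the axis of $u$, and the stabilizer fixes this whole line. This gives the hypotheses on arcs and tripods in Theorem~\ref{thm:rips}.

The elements of a bounded subgroup have finite translation length, so they are elliptic in $Y$. By Serre's lemma, its finitely generated subgroups fix points of $Y$. A large subgroup fixes at most one point. By \eqref{eq:large}, every bounded subgroup of $H$ is therefore elliptic in $Y$. So Theorem~\ref{thm:rips} applies.

\emph{Step 2: the splitting.}
The setwise stabilizer of an arc is small. The kernel of a piece of Seifert type fixes a tripod, so it is finite.

The stabilizer of an axial piece lies in $E(u)$, for any $u$ that translates the piece non-trivially. Indeed, let $g$ preserve the piece. By saturation there are $x,y\in X^*$ with $d(x,y)/\lambda$ infinite that are moved only $O(\lambda)$ by $u$ and by $gug^{-1}$. Lemma~\ref{lem:arc} at scale $d(x,y)$ gives $E(gug^{-1})=E(u)$, so $g\in E(u)$.

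Thus the skeleton has small edge stabilizers. Every subgroup that fixes a point of $Y$ is elliptic in the skeleton. So a minimal invariant subtree of the skeleton, possibly a vertex, is a small splitting of $H$. By the choice of $H$, all its edge groups have order greater than $N$.

\emph{Step 3: the vertex groups.}
For each vertex $v$ of the quotient graph we introduce unknowns and conditions. For any faithful $\psi$, a solution will define a homomorphism $\varphi_v:H_v\to\Gamma^*$. It will agree with $\psi$ up to conjugation on the leaves of a fixed hierarchy of $H_v$ and on the incident edge groups. The values of $\varphi_v$ and the conjugators $c_e$ will be fixed words in $\psi$ and the unknowns. For $\psi=\iota$ we find a solution and a point $x_v\in X^*$ such that
\begin{equation}\label{eq:short}
d(x_v,\varphi_v(h)x_v)=o(\lambda)\qquad(h\in H_v).
\end{equation}

If $v$ is a point or an arc, then $H_v$ fixes a point of $Y$. Take $\varphi_v=\psi|_{H_v}$ and the trivial hierarchy.

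Suppose that $v$ is of Seifert type. Bounded subgroups of $H_v$ are peripheral, so the splittings in Fact~\ref{fact:surface}(1) are small. A common refinement has peripheral leaves. As unknowns take the images of finitely many generators, and one conjugator for each of the finitely many peripheral subgroups in Fact~\ref{fact:surface}. Finitely many equations say that $\varphi_v$ is a homomorphism that agrees with $\psi$ on these subgroups, up to these conjugators. For $\psi=\iota$, Fact~\ref{fact:surface}(2) and saturation give a solution satisfying \eqref{eq:short}.

Suppose that $v$ is axial, and choose $u\in H_v$ as in Step~2. Write the action on the line as $t\mapsto\epsilon(h)t+b(h)$, with $\epsilon(h)=\pm1$. Its image $\bar H_v$ is finitely generated. So the cocycle $b$ is a real combination $\sum_i\beta_i\chi_i$ of finitely many integer valued cocycles on $\bar H_v$. Here a cocycle satisfies $\chi(hh')=\chi(h)+\epsilon(h)\chi(h')$. The actions $t\mapsto\epsilon(h)t+2\chi_i(h)$ on the simplicial line give small splittings of $H_v$. The leaves of a common refinement have finite image in $\bar H_v$, and so do the incident edge groups. Take unknowns $z_i\in Z(\psi(u))$ and put
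\[
\varphi_v(h)=\Big(\prod_i z_i^{2\chi_i(h)}\Big)\psi(h).
\]
This is a homomorphism, since $\psi(h)$ acts on $Z(\psi(u))$ by $\epsilon(h)$. It equals $\psi$ on the kernel of $H_v\to\bar H_v$. On the group generated by this kernel and a reflection $r$, it equals $\psi$ conjugated by $\prod_i z_i^{\chi_i(r)}$. Now let $\psi=\iota$. As orbits are dense, the generator of $Z(u)$ has translation length $o(\lambda)$. So we can choose $z_i$ to translate the line by $-\beta_i/2$. Then $\varphi_v(H_v)$ fixes the origin, which gives \eqref{eq:short}.

\emph{Step 4: the edges.}
Orient the edges, and keep the solution found for $\psi=\iota$. For an edge $e$ from $v$ to $w$, the elements of $C_e$ move both $x=c_e^{-1}x_v$ and $y=t_ec_{\bar e}^{-1}x_w$ by $o(\lambda)$. If $d(x,y)=o(\lambda)$, define $g_e$ by \eqref{eq:ge}.

Otherwise Lemma~\ref{lem:arc} gives $u\in C_e$ with $C_e\le E^+(u)$, whose axis passes within $o(\lambda)$ of $x$ and $y$. Its translation length is $o(\lambda)$, so $d(x,zy)=o(\lambda)$ for some $z\in Z(u)$. Add an unknown $z_e\in Z(\psi(u))$, put $g_e=c_ez_e\psi(t_e)c_{\bar e}^{-1}$, and take $z_e=z$ when $\psi=\iota$. For every faithful $\psi$, the element $z_e$ centralizes $\psi(C_e)$, so \eqref{eq:glue} still holds.

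Gluing now defines a valid recipe. For $\psi=\iota$ we have $d(x_v,g_ex_w)=o(\lambda)$ for every edge. Together with \eqref{eq:short}, this shows that every $\varphi(h)$ moves $x_{v_0}$ by $o(\lambda)$. Hence $\|\varphi\|_S<\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyl}]
Suppose that the theorem fails, and take $H$ and $S$ as above. There are countably many recipes, and failing to be shortened by a given recipe is an internal condition. By Proposition~\ref{prop:short} and saturation, finitely many valid recipes suffice to shorten all faithful specializations. Let $\HH$ be a common refinement of their hierarchies. By Lemma~\ref{lem:hier}(4), some $\psi\in\Omega(\HH)$ minimizes $\|\psi\|_S$.

By Lemma~\ref{lem:hier}(1), $\psi$ is a specialization. The leaves of $\HH$ are conjugate to admissible subgroups of $\psi(H)$. If $\psi(H)$ were good, they would be good, and so would $H$. Hence $\psi(H)$ is bad, and $\psi$ is faithful by minimality. One of the recipes shortens $\psi$ to a homomorphism $\varphi$, which again lies in $\Omega(\HH)$. This contradicts the choice of $\psi$.
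\end{proof}

\begin{cor}\label{cor:acyl}
Let $R\le\Gamma^*$ be countable, let $p_1,\dots,p_l\in T$ lie in distinct $R$-orbits, and let $C_i=\Stab_R(p_i)$. If $R$ is generated by the $C_i$ and a finite set, then $R$ is finitely presented relative to $C_1,\dots,C_l$ and finitely many finitely generated bounded subgroups.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:acyl} and Lemma~\ref{lem:hier}, $R$ is finitely presented relative to bounded leaves, which we may replace by conjugates. If $C_i$ is not finitely generated, it fixes only $p_i$ by \eqref{eq:large}. A conjugate of a leaf that contains $C_i$ then equals $C_i$. Distinct such $i$ give distinct leaves. The other leaves are finitely generated by Lemma~\ref{lem:relpres}. Finally, adding the finitely generated $C_i$ to the family costs only finitely many relations.
\end{proof}

\section{The Product Case: a Counterexample}\label{sec:product}

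Before turning to general HHGs, we show that some form of acylindricity is needed already for a product of two trees.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $\Gamma_0$ act freely and cocompactly on a product $T_1\times T_2$ of locally finite regular trees, preserving the factors and acting on them without inversions. Choose it so that its image in $\operatorname{Aut}(T_1)$ is not discrete. Such lattices are constructed in \cite{BM,Wi}. Let $P$ be the stabilizer of a vertex $v\in T_1$, and put
\[
\Gamma=\langle\,\Gamma_0,t\mid [t,p]=1\text{ for all }p\in P\,\rangle .
\]
This is the fundamental group of the graph of groups $T_1/\Gamma_0$ with one extra loop, which has edge group $P$. Its Bass--Serre tree $T_1'$ is locally finite. The group $\Gamma$ also acts on $T_2$, with $t$ acting trivially. Vertex stabilizers of $T_1'$ are conjugate to vertex stabilizers of $T_1$, so they act freely and cocompactly on $T_2$. Hence $\Gamma$ acts freely and cocompactly on $T_1'\times T_2$. It is an HHG with three domains, namely the two trees and a point in which both are nested. Each domain is invariant, so $\Gamma$ is colorable.

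Let $g_1,\dots,g_k$ generate $\Gamma_0$, and consider the system
\[
\Sigma=\{\,[x,wyw^{-1}]:w\in\mathbb F(z_1,\dots,z_k)\,\}.
\]
Substitute $z_i=g_i$ and $y=t$. By Britton's lemma, for $g,h\in\Gamma_0$ the element $h$ commutes with $gtg^{-1}$ exactly when it fixes $gv$. By non-discreteness, every finite subset of the orbit $\Gamma_0v$ is fixed by some $h$ that acts non-trivially on $T_1$, and hence on this orbit. Taking $x=h$ shows that every finite subsystem has a solution outside $V_\Gamma(\Sigma)$.
\end{proof}

\section{The General Case}\label{sec:general}

\subsection{Product Regions and Weak Acylindricity}

From now on $\Gamma$ is a weakly acylindrical HHG with a word metric. It has finitely many orbits of domains, and it is finitely presented \cite[Section~7]{BHS2}. We write $\sqsubseteq$, $\sqsubset$, $\perp$ and $\pitchfork$ for nesting, proper nesting, orthogonality and transversality. The \textbf{level} of $U$ is the largest number of domains in a nesting chain that ends at $U$. Levels are bounded. We may assume that the projections $\pi_U:\Gamma\to\C U$ are uniformly coarsely onto \cite[Proposition~1.16]{DHS}. This replaces each $\C U$ by an invariant quasiconvex subspace, so it preserves weak acylindricity.

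There is a constant $\kappa$ for which the following standard facts hold.
\begin{enumerate}
\item[(H1)] The maps $\pi_U$ are uniformly coarsely Lipschitz. A bound on all $d_U(x,y)$ gives a bound on $d(x,y)$. For given $x,y$, only finitely many $U$ have $d_U(x,y)>\kappa$ \cite[Sections~1 and~4]{BHS2}.
\item[(H2)] If $d_U(x,y)>\kappa$, and $U\pitchfork V$ or $U\sqsubset V$, then $\rho^U_V$ is $\kappa$-close to every geodesic from $\pi_V(x)$ to $\pi_V(y)$. This is consistency together with bounded geodesic image.
\item[(H3)] For each $C$ there is $n$ such that, if $d_{U_i}(x,y)>\kappa$ for $n$ distinct domains $U_i$, then some $U_i$ is properly nested in a domain $V$ with $d_V(x,y)>C$ \cite[Lemma~2.5]{BHS2}.
\item[(H4)] For all $U,x,y$ there is a point $x\star_Uy\in\Gamma$ whose projection to $\C V$ is $\kappa$-close to $\pi_V(x)$ if $V\sqsubseteq U$, to $\pi_V(y)$ if $V\perp U$, and to $\rho^U_V$ otherwise \cite[Section~5]{BHS2}. If $U\perp U'$, then $\rho^U_V$ and $\rho^{U'}_V$ are $\kappa$-close whenever both are defined \cite[Lemma~1.5]{DHS}.
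\item[(H5)] For non-empty $A\subseteq\Gamma$ and $y\in\Gamma$ there is $z\in\Gamma$ such that, for all $V$, the point $\pi_V(z)$ is $\kappa$-close to the projection of $\pi_V(y)$ onto the convex hull of $\pi_V(A)$. This is the gate of $y$ in the hull of $A$ \cite[Lemmas~5.5 and~6.2]{BHS2}.
\end{enumerate}

Weak acylindricity enters the proof only through the next lemma.

\begin{lem}\label{lem:kernel}
Suppose that $\C U$ is unbounded. Let $Q_r\subseteq\Gamma_U$ refer to the action on $\C U$, and let $K$ be the normal subgroup $\bigcup_rQ_r$.
\begin{enumerate}
\item One of the following holds.
\begin{enumerate}
\item $K=Q_r$ for some $r$, and $\Gamma_U/K$ acts acylindrically on a hyperbolic graph that is equivariantly quasi-isometric to $\C U$.
\item $\C U$ is a quasi-line on which $K$ acts coboundedly.
\end{enumerate}
\item For each $r$, the numbers $d_V(1,g)$ with $g\in Q_r$ and $V\sqsubseteq U$ are bounded.
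\item $1\star_U\Gamma\subseteq Q_\rho B$ for some finite $B\subseteq\Gamma$.
\item $K$ is finitely generated.
\item In case (a) there is $D$ such that each $x\in\Gamma$ admits $z\in\Gamma$ with $d_U(x,z)\le D$ and $d_V(z,kz)\le D$ for all $k\in K$ and $V\sqsubseteq U$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $K$ contains a loxodromic, then $\C U$ lies in a bounded neighborhood of its axis, and (b) holds. Suppose that it does not. Finitely many elements of $K$ act as shifts on the middle of any sufficiently long geodesic. As they are not loxodromic, they move this middle part by a uniformly bounded amount. By weak acylindricity there is $n$ such that, among any $n$ elements of $K$, two differ by an element of $Q_{2\rho}$. So $K$ is covered by finitely many sets $kQ_{2\rho}$ with $k\in K$, and $K=Q_r$ for some $r$. The required graph has the $K$-orbits in $\C U$ as vertices, joined when they are at distance at most $1$.

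(2) Fix $y$ with $d_U(1,y)$ large compared with $r$ and $\kappa$. Let $g\in Q_r$ and $V\sqsubset U$. By (H2), one of $d_V(1,g)$ and $d_V(y,gy)$ is at most $\kappa$. In the second case $d_V(1,g)\le d_V(1,y)+\kappa+d_{g^{-1}V}(y,1)$, which is bounded by (H1).

(3) Fix $y$ with $d_U(1,y)$ large. For $e\in\Gamma$ put $x_e=1\star_Ue$ and $y_e=y\star_Ue$. Then $d(x_e,y_e)$ is bounded independently of $e$, and $d_U(x_e,y_e)>\kappa$. By (H1), the pair $(x_e^{-1}y_e,\,x_e^{-1}U)$ takes finitely many values. If $e$ and $f$ give the same value, then $g=x_ex_f^{-1}$ lies in $\Gamma_U$ and sends $y_f$ to $y_e$. So $g$ moves $\pi_U(1)$ and $\pi_U(y)$ by an amount that depends only on the HHG constants. By weak acylindricity, all such $g$ lie in finitely many translates of the conjugation invariant set $Q_\rho$. Since $x_e=gx_f$, choosing one $f$ for each value proves (3).

(4) By (2) and (H1), each $g\in Q_r$ is at bounded distance from $1\star_Ug$. Here we use that $d_V(g,\rho^U_V)=d_{g^{-1}V}(1,\rho^U_{g^{-1}V})$ is bounded for $g\in\Gamma_U$. So, by (3), for $r\ge\rho$ the set $Q_r$ is at finite Hausdorff distance from the coarsely connected set $1\star_U\Gamma$. Hence $Q_r$ lies in a finitely generated subgroup of $K$. In both cases (a) and (b), $Q_r$ generates $K$ for large $r$.

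(5) Choose $y$ with $d_U(x,y)$ large, and apply (H5) to $A=Kx$ and $y$. As $\pi_U(Kx)$ is uniformly bounded, so are $d_U(x,z)$ and $d_U(z,kz)$. Let $V\sqsubset U$. By equivariance, $\pi_V(kz)$ is uniformly close to the projection of $\pi_V(ky)$ onto the hull of $\pi_V(Kx)$. By (H2), one of the sets $\pi_V(Kx)$ and $\pi_V(Ky)$ is uniformly bounded. In either case $d_V(z,kz)$ is uniformly bounded.
\end{proof}

\begin{rem}\label{rem:strict}
Suppose that an HHG is colorable and strictly acylindrical in the sense of \cite{Oh}. Each $\C U$ embeds quasi-isometrically and equivariantly in a quasi-tree of metric spaces. So a finite index subgroup of $\Gamma_U$, and hence $\Gamma_U$, acts acylindrically on $\C U$. The HHG is therefore weakly acylindrical. Moreover, if $\C U$ is unbounded then $Q_\rho$ is finite, and by (3) so is $1\star_U\Gamma$. Thus no two unbounded domains are orthogonal, and the group is hyperbolic by \cite[Corollary~2.16]{BHS3}.
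\end{rem}

\subsection{The Ultrapower of an HHG}

Let $\XX=\Gamma^*/\Gamma$, which is $\Gamma^*$ modulo finite distance, and let $\bo$ be the trivial coset. For $U\in\Sf^*$ let $T_U$ be the corresponding ultraproduct of hyperbolic spaces, again modulo finite distance. Each $x\in\XX$ has a coordinate $x_U\in T_U$. Put
\[
\Far(x,y)=\{U\in\Sf^*:x_U\ne y_U\}.
\]
By saturation, an internal set of finite numbers has a real bound. So (H1) shows that a point of $\XX$ is determined by its coordinates. In particular, $\star_U$ is well defined on $\XX$.

Let $\mathbf P_U$ be the set of $x\in\XX$ such that $x_V$ is the class of $\rho^U_V$ whenever $U\pitchfork V$ or $U\sqsubset V$. A \textbf{$U$-fiber} is a subset of $\mathbf P_U$ obtained by fixing all coordinates orthogonal to $U$; that is, a set $\XX\star_Ue$. We regard $U$ as part of the data of the fiber.

Let $N_U$ be the kernel of the action of $\Stab_{\Gamma^*}(U)$ on $T_U$. A point $x\in\mathbf P_U$ is \textbf{$U$-regular} if $(kx)_V=x_V$ for all $k\in N_U$ and $V\sqsubseteq U$. This depends only on the coordinates of $x$ that are nested in $U$.

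\begin{lem}\label{lem:fiber}
Suppose that $T_U$ is not a point, and let $\Phi$ be a $U$-fiber.
\begin{enumerate}
\item $N_U$ acts transitively on the set of $U$-fibers.
\item Every point of $T_U$ is the $U$-coordinate of a $U$-regular point of $\Phi$.
\item The group $K_\Phi=N_U\cap\Stab(\Phi)$ is finitely generated, and it fixes every $U$-regular point of $\Phi$.
\item Let $R$ be countable with $K_\Phi\le R\le\Stab(\Phi)$. Suppose that $R$ is generated by a finite set and the stabilizers $C_1,\dots,C_l$ in $R$ of $l\ge1$ points of $T_U$ in distinct $R$-orbits. Then $R$ is finitely presented relative to the $C_i$ and finitely many finitely generated subgroups, each fixing a point of $T_U$.
\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many orbits of domains, so we may assume $U\in\Sf$. Then $N_U=\bigcup_rQ_r^*$. We have $\bo=\bo\star_U\bo\in\mathbf P_U$, and $\bo$ is $U$-regular by Lemma~\ref{lem:kernel}(2). Every fiber contains a point $\bo\star_Ue$, and this point lies in $N_U\bo$ by Lemma~\ref{lem:kernel}(3). This proves (1).

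In case (a), part (2) follows from Lemma~\ref{lem:kernel}(5). In case (b), the group $\Gamma_U^*$ is transitive on $T_U$ and preserves regularity, so we can use translates of $\bo$. In both cases we then move the point into $\Phi$ using $\star_U$.

The second claim of (3) is immediate. For the first, we may assume $\bo\in\Phi$ by (1). Then $K_\Phi=N_U\cap\Gamma=K$, which is finitely generated.

For (4), first consider $R/K_\Phi$. In case (a) it is a subgroup of $(\Gamma_U/K)^*$, and Corollary~\ref{cor:acyl} applies. In case (b) it acts faithfully on $T_U\cong\R^*/\{\text{finite numbers}\}$ by maps $t\mapsto\pm t+b$. So the $C_i/K_\Phi$ are finite, and $R/K_\Phi$ is finitely generated and virtually abelian, hence finitely presented. In both cases the conclusion holds for $R/K_\Phi$.

Now take preimages of the subgroups and lift the relators. Since $K_\Phi$ is finitely generated, finitely many further relations identify its copies in these preimages and describe the action of the additional generators on it.
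\end{proof}

\begin{defn}
A pair $(x,y)$ in $\XX$ is a \textbf{segment with domain $U$} if $x$ and $y$ are $U$-regular points of one $U$-fiber and $x_U\ne y_U$. Its level is the level of $U$. An element $s\in\Gamma^*$ is \textbf{regular of level $j$} if $(\bo,s\bo)$ is a segment of level $j$.
\end{defn}

The domain of a segment is the largest member of $\Far(x,y)$, so it is unique. By Lemma~\ref{lem:fiber}(1) and regularity, each parallel copy $(x\star_Ue,\,y\star_Ue)$ is a translate of $(x,y)$ by an element of $N_U$.

Let $(x,y)$ and $(y,z)$ be segments with domains $V\perp W$. Comparing coordinates shows that $x\star_Vz=z\star_Wx$. Call this point $y'$. Then $(x,y')$ is a translate of $(y,z)$ with domain $W$, and $(y',z)$ is a translate of $(x,y)$ with domain $V$. We call $x,y,z,y'$ a \textbf{square}.

\begin{lem}\label{lem:squares}
For regular elements $s$ and $s'$, there are finitely many $\Gamma$-orbits of squares with a corner of the form $\gamma s\bo,\ \bo,\ \gamma's'\bo$, where $\gamma,\gamma'\in\Gamma$.
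\end{lem}

\begin{proof}
Let $V$ and $V'$ be the domains of $s$ and $s'$. Since $\bo$ is $V$-regular, the internal set $1\star_V\Gamma^*$ lies in $N_V\Gamma$. By saturation it lies in $N_VB$ for a finite $B\subseteq\Gamma$. The same holds for $V'$.

We may assume $\gamma=1$. Put $W=\gamma'V'$, so that $W\perp V$, and let $z=1\star_V(\gamma'\star_W\gamma')\in\Gamma^*$. Since $\bo\in\mathbf P_V\cap\mathbf P_W$, we have $z\in\Gamma$. By (H4) and (H1), $z$ is uniformly close to $\gamma'\star_Wz$. So, after enlarging $B$ independently of $\gamma'$, we can write $z=kb=\gamma'k'b'$ with $b,b'\in B$, $k\in N_V$ and $k'\in N_{V'}$.

Then $k,k'\in\Gamma$. By Lemma~\ref{lem:fiber}(3), $k$ fixes $s\bo$ and $k'$ fixes $s'\bo$. Hence $k^{-1}$ carries the corner to $s\bo,\ \bo,\ bb'^{-1}s'\bo$. A square is determined by a corner, so the lemma follows.
\end{proof}

Let $G_j$ be the subgroup of those $g\in\Gamma^*$ for which all members of $\Far(\bo,g\bo)$ have level at most $j$. Then $G_0=\Gamma$, and $G_j=\Gamma^*$ for large $j$. For points $g\bo$ and $h\bo$ of one $U$-fiber, with $U$ of level $j$, we have
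\begin{equation}\label{eq:level}
(g\bo)_U=(h\bo)_U\iff g^{-1}h\in G_{j-1}.
\end{equation}

\begin{lem}\label{lem:generate}
$G_j$ is generated by $G_{j-1}$ and the regular elements of level $j$.
\end{lem}

\begin{proof}
Let $g\in G_j$, and put $x=\bo$ and $y=g\bo$. The numbers $d_V(1,g)$ with $V$ of level greater than $j$ have a real bound. By (H3), $\Far(x,y)$ has finitely many members of level $j$. We induct on their number. If there are none, then $g\in G_{j-1}$.

Otherwise let $U$ be one of them. Choose $U$-regular points $x',y'$ in the fiber $\XX\star_Ux$ with $x'_U=x_U$ and $y'_U=y_U$. Then $(x',y')$ is a segment. Let $V\notin\Far(x,y)$ have level at least $j$. Then $x'_V=y'_V=x_V=y_V$. This is clear if $V\perp U$, and otherwise it follows from (H2). So $\Far(x,x')$ and $\Far(y',y)$ have no members of level greater than $j$, and fewer members of level $j$. Apply the induction hypothesis to translates of these two pairs.
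\end{proof}

\subsection{Relations Inside a Fiber}

Call a subgroup $\Lambda\le\Gamma^*$ \textbf{closed} if it is countable, contains $\Gamma$, and for each $j\geq 1$ the group $\Lambda_j=\Lambda\cap G_j$ is generated by $\Lambda_{j-1}$ and regular elements of level $j$. By repeated use of Lemma~\ref{lem:generate}, every countable subset of $\Gamma^*$ lies in a closed subgroup.

Fix a closed $\Lambda$ and a finite symmetric set $S\subseteq\Lambda$ of regular elements of level $j$. For $s\in S$, let $\Phi(s)$ be the fiber of the segment $(\bo,s\bo)$. Note that $s\Phi(s^{-1})=\Phi(s)$. Let $\Gamma\le A\le\Lambda_{j-1}$. A \textbf{fiber word} over $A$ is a word
\[
s_1a_1s_2\cdots a_{m-1}s_m\qquad\text{with } s_k\in S,\quad a_k\in A,\quad a_k\Phi(s_{k+1})=\Phi(s_k^{-1}).
\]
The last condition says that the $m$ segments traced by the word all have the same fiber. A fiber word \textbf{returns} if its value lies in $G_{j-1}$.

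\begin{prop}\label{prop:fiberwords}
There is a finite set $F(S)\subseteq\Lambda_{j-1}$ such that the following hold whenever $A\supseteq F(S)$.
\begin{enumerate}
\item The value of every returning fiber word over $A$ lies in $A$.
\item Let $\hat L$ be obtained from $A$ by adding the generators $S$ and equating each returning fiber word with its value. If $A$ is finitely generated and all finitely generated subgroups of $G_{j-1}$ are tame, then the natural map $\hat L\to\Gamma^*$ is tame.
\end{enumerate}
\end{prop}

\begin{proof}
The fibers $\Phi(s_k^{\pm1})$ of a fiber word lie in one $\Lambda$-orbit. So we may assume that all the $\Phi(s)$ lie in one $\Lambda$-orbit. In general, take the union of the finite sets obtained for the different orbits, and amalgamate the groups $M$ below over $A$.

Among the $\Phi(s)$, choose representatives $\Phi_1,\dots,\Phi_l$ of the $\Lambda_{j-1}$-orbits. For $s\in S$ choose $b_s\in\Lambda_{j-1}$ with $b_s\Phi(s)=\Phi_{i(s)}$. Choose $t_i\in\Lambda$ with $t_i\Phi_i=\Phi_1$ and $t_1=1$. Let $U$ be the domain of $\Phi_1$, and put
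\[
D_i=\Stab_{\Lambda_{j-1}}(\Phi_i),\qquad C_i=t_iD_it_i^{-1},\qquad p_i=(t_i\bo)_U,\qquad
y_s=t_{i(s)}\,b_s\,s\,b_{s^{-1}}^{-1}\,t_{i(s^{-1})}^{-1}.
\]
Let $R\le\Stab_\Lambda(\Phi_1)$ be generated by the $C_i$ and the $y_s$. Since $\bo$ is a $U$-regular point of $\Phi_1$, we have $K_{\Phi_1}\le\Gamma$. So $K_{\Phi_1}\le C_1\le R$.

Let $h\in R$. By \eqref{eq:level}, $hp_{i'}=p_i$ exactly when $t_i^{-1}ht_{i'}\in\Lambda_{j-1}$. This element carries $\Phi_{i'}$ to $\Phi_i$. Therefore
\begin{equation}\label{eq:orbits}
hp_{i'}=p_i\iff t_i^{-1}ht_{i'}\in\Lambda_{j-1}\iff i=i'\text{ and }h\in C_i .
\end{equation}
So Lemma~\ref{lem:fiber}(4) applies. The group $R$ is finitely presented relative to the $C_i$ and finitely generated groups $P_1,\dots,P_n$ that fix points of $T_U$. By Lemma~\ref{lem:fiber}(2) and \eqref{eq:level}, each $P_k$ is conjugate in $\Gamma^*$ into $G_{j-1}$.

Apply Lemma~\ref{lem:relpres} to $R$ and the set $\{y_s\}$, to get finite sets $F_i\subseteq C_i$. Let $F(S)$ consist of the elements $b_s$ and the sets $t_i^{-1}F_it_i$. Given $A\supseteq F(S)$, put $C_i'=t_i(D_i\cap A)t_i^{-1}$. That lemma gives $R'\le R$ that contains all $y_s$, is finitely presented relative to the $C_i'$ and the $P_k$, and satisfies $R'\cap C_i=C_i'$.

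Let $M$ be obtained from the free product $A*R'$ by adding generators $\tau_1,\dots,\tau_l$ and relations
\[
\tau_i\,d\,\tau_i^{-1}=(t_idt_i^{-1})\in C_i'\qquad(d\in D_i\cap A).
\]
It maps to $\Gamma^*$ by $\tau_i\mapsto t_i$. These relations eliminate the $C_i'$, so $M$ is finitely presented relative to $A$ and the $P_k$. Lift each $s\in S$ to
\[
\tilde s=b_s^{-1}\,\tau_{i(s)}^{-1}\,y_s\,\tau_{i(s^{-1})}\,b_{s^{-1}}\in M.
\]
Consider a fiber word. For each $k$ the indices $i(s_k^{-1})$ and $i(s_{k+1})$ agree, and $b_{s_k^{-1}}a_kb_{s_{k+1}}^{-1}$ lies in the corresponding group $D_i\cap A$. So the lift of the word has the form $b^{-1}\tau_i^{-1}h\tau_{i'}b'$, with $b,b'\in A$ and $h\in R'$. If the word returns, then \eqref{eq:orbits} gives $i=i'$ and $h\in R'\cap C_i=C_i'$. The lift then lies in $A$.

This proves (1). It also shows that $\hat L\to\Gamma^*$ factors through $M$. Under the hypotheses of (2), the groups $A$ and $P_k$ are tame, so $M\to\Gamma^*$ is tame.
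\end{proof}

\subsection{Proof of Noetherianity}

\begin{thm}\label{thm:tame}
If $\Gamma$ is a weakly acylindrical HHG, then every finitely generated subgroup of $\Gamma^*$ is tame.
\end{thm}

\begin{proof}
We show by induction on $j$ that every finitely generated $L\le G_j$ is tame. For $j=0$ this holds because $\Gamma$ is finitely presented. Let $j\ge1$, and choose a closed $\Lambda\supseteq L$.

\emph{Step 1: enlarging $L$.}
Choose a finite symmetric set $S_j\subseteq\Lambda$ of regular elements of level $j$, and a finite set $W_{j-1}\subseteq\Lambda_{j-1}$, such that $L\le\langle S_j,W_{j-1}\rangle$. Enlarge $W_{j-1}$ to contain $F(S_j)$. Repeat this with $\langle W_{j-1}\rangle$ in place of $L$, and continue down to level $1$. Put $L_i=\langle\Gamma,S_1,\dots,S_i\rangle$. Then $L\le L_j$, and $F(S_i)\subseteq L_{i-1}$ for every $i$.

Let $\hat L$ be the group of Proposition~\ref{prop:fiberwords}(2) for $S=S_j$ and $A=L_{j-1}$. The map $\hat L\to\Gamma^*$ is tame, and its image is $L_j$. We shall show that its kernel is finitely normally generated. This suffices, since we can then add finitely many relations to a finitely presented group through which the map factors.

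\emph{Step 2: a covering space.}
Let $\Delta$ be the connected graph with vertex set $L_j\bo$ whose edges are the $L_j$-translates of the segments $(\bo,s\bo)$, for $s\in S_1\cup\dots\cup S_j$. Since $\Gamma\le L_j$, any $\Gamma^*$-translate of an edge that has an endpoint in $\Delta$ is an edge. So two adjacent edges with orthogonal domains span a square in $\Delta$.

Define $\hat\Delta$ in the same way, with vertex set $\hat L/\Gamma$. The map $\hat\Delta\to\Delta$ is a covering. To see this, suppose that $s\bo=\gamma s'\bo$ with $\gamma\in\Gamma$. Then $s$ and $s'$ have the same level. If this level is less than $j$, the relation $s^{-1}\gamma s'\in\Gamma$ holds in $A$. If it is $j$, then $s^{-1}\gamma s'$ is a returning fiber word. In both cases the relation holds in $\hat L$, which gives local injectivity.

The deck group is the kernel of $\hat L\to L_j$. By Lemma~\ref{lem:squares}, $\Delta$ has finitely many $L_j$-orbits of squares. By killing finitely many elements of the kernel, we get a quotient $\tilde L$ of $\hat L$ and a covering $\tilde\Delta\to\Delta$ in which every square lifts to a loop. Call two paths in $\Delta$ \emph{equivalent} if they have lifts to $\tilde\Delta$ with the same endpoints. Each of the following moves replaces a path by an equivalent one.
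\begin{itemize}
\item[(M1)] Replace two consecutive edges with orthogonal domains by the other two sides of their square. This exchanges the order of the two domains.
\item[(M2)] Suppose that a subpath begins and ends with an edge of domain $U$, that all its domains are nested in $U$, and that its endpoints have the same $U$-coordinate. Replace it by a path whose edges all have level less than the level $i$ of $U$.
\end{itemize}
To justify (M2), note that the subpath stays in one $U$-fiber. So it is traced by a fiber word in $S_i$ over $L_{i-1}$, which returns by \eqref{eq:level}. By Proposition~\ref{prop:fiberwords}(1), its value lies in $L_{i-1}$. The word equals its value in $\hat L$: for $i=j$ by definition, and for $i<j$ because it is a word in $A$.

\emph{Step 3: reducing paths.}
Let $n_i$ be the number of edges of level $i$ in a path. Call a path \emph{reduced} if it minimizes $(n_j,\dots,n_1)$ lexicographically in its equivalence class. Subpaths of reduced paths are reduced. We claim that in a reduced path from $x$ to $y$, the domain of every edge is nested in a member of $\Far(x,y)$.

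We induct on the length. Suppose that the claim fails for some edge. Let $U$ contain its domain and be maximal among the domains of the path. Then $U\notin\Far(x,y)$. By maximality, only edges of domain $U$ change the $U$-coordinate. So there are at least two such edges, and the subpath $q$ from the first of them to the last has endpoints with the same $U$-coordinate.

Consider the subpath strictly between two consecutive edges of domain $U$. Its endpoints lie in $\mathbf P_U$, so they differ only in coordinates that are nested in $U$ or orthogonal to $U$. By induction, each of its domains is nested in $U$ or orthogonal to $U$. The same therefore holds for all of $q$. By (M1), $q$ is equivalent to a path $q_1q_2$ with the same domains, where those of $q_1$ are nested in $U$ and those of $q_2$ are orthogonal to $U$. Now (M2) applies to $q_1$ and decreases $(n_j,\dots,n_1)$. This contradiction proves the claim.

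By the claim, a reduced closed path has no edges. So every loop in $\Delta$ lifts to a loop in $\tilde\Delta$. Hence $\tilde\Delta=\Delta$ and $\tilde L=L_j$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Theorem~\ref{thm:tame} with Lemma~\ref{lem:tame}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mcg}]
The mapping class group is an HHG whose domains are the essential subsurfaces \cite[Section~11]{BHS2}. If $U$ is disconnected, then $\C U$ is bounded and there is nothing to check. If $U$ is connected and not an annulus, then $\Gamma_U$ acts on $\C U$ through the mapping class group of $U$. That group acts acylindrically \cite{Bo}, so we can take $\rho=0$.

If $U$ is an annulus, then $\C U$ is a quasi-line, and every isometric action on a quasi-line is weakly acylindrical. Indeed, an isometry that moves two distant points by at most $\varepsilon$ preserves the ends. Up to uniformly bounded error it is a translation by at most $\varepsilon$. Two such isometries whose translations differ by at most $1$ differ by an element of $Q_\rho$, for a fixed $\rho$.

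So the mapping class group is weakly acylindrical, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
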